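\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\intr}{int}

\title{Exponentially Mixing Flows without Equilibria on Tori,\\
and with Equilibria on Every Closed Manifold}
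\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $d\ge3$ we construct a smooth, autonomous, divergence-free and nowhere-vanishing vector field on $\T^d$ whose flow mixes exponentially. For $d=3$ this settles the problem left open by Jiang and Zhang, whose example has sixteen equilibria. If finitely many equilibria are allowed, the torus can be replaced by any closed connected manifold of dimension at least three, with any smooth volume. We change the topology of an Anosov suspension by inserting plugs that delay orbits without displacing them. We then prove that a generic position of the plugs and a random time change give exponential mixing.
\end{abstract}

\section{Introduction and main results}

An incompressible flow mixes a passive scalar by moving its oscillations to small scales. Correlation functions record how fast this happens. If a flow $\varphi^t$ on a closed manifold $M$ preserves a probability measure $\nu$, put
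\[
\Corr_{\nu,\varphi}(f,g;t)=\int_M f\,(g\circ\varphi^t)\,d\nu-\int_M f\,d\nu\int_M g\,d\nu .
\]

\begin{definition}
The flow is \emph{exponentially mixing} if for every $0<\alpha<1$ there are $C_\alpha,c_\alpha>0$ with
\[
|\Corr_{\nu,\varphi}(f,g;t)|\le C_\alpha e^{-c_\alpha t}\|f\|_{C^\alpha}\|g\|_{C^\alpha}
\qquad(f,g\in C^\alpha(M),\ t\ge0).
\]
\end{definition}

Elgindi and Zlato\v s \cite{EZ} asked for exponential mixers on $\T^d$ that are smooth uniformly in time. There are time-periodic Lipschitz examples \cite{ELM} and smooth examples with random time dependence \cite{BCG}. Jiang and Zhang \cite{JZ} recently found the first smooth autonomous example on $\T^3$. It comes from an Anosov suspension, which mixes exponentially by \cite{TZ}, through a surgery that creates sixteen equilibria. They leave open the existence of a nowhere-vanishing example, and they announce work on the dimensions not divisible by three. Our first result covers both problems.

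\begin{theorem}\label{thm:tori}
For every $d\ge3$ there is a $C^\infty$ nowhere-vanishing autonomous divergence-free vector field on $\T^d$ whose flow is exponentially mixing with respect to Lebesgue measure.

The same holds on $V\times\T$, for any smooth probability volume, if $V$ is a closed connected orientable surface or any closed connected manifold of dimension at least three.
\end{theorem}

On an arbitrary closed manifold of dimension at least three, Hu, Pesin and Talitskaya \cite{HPT} constructed volume-preserving Bernoulli flows, with no rate of mixing. Our second result gives an exponential rate in the same generality.

\begin{theorem}\label{thm:all}
Let $M$ be a closed connected manifold of dimension at least three, orientable or not, and let $\nu$ be a smooth probability volume on $M$. There is a $C^\infty$ vector field on $M$, with finitely many zeros, whose flow preserves $\nu$ and is exponentially mixing.
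\end{theorem}

The range of dimensions is optimal in both theorems. Exponential mixing implies positive entropy \cite{DKRH}, whereas flows in dimension at most two have zero entropy \cite{Young}.

The time-one map in Theorem~\ref{thm:all} is a $C^\infty$ volume-preserving diffeomorphism with exponential decay of correlations. The existence of such a system on every closed manifold of dimension at least three is stated as a conjecture in \cite{Ounesli}, where the question is attributed to Dolgopyat and Pesin. That paper treats homeomorphisms of a class of manifolds of dimension at least four.

Like \cite{JZ}, we perform surgery on the suspension of a toral automorphism. Our surgeries take place inside flow boxes instead of along periodic orbits. In each box we put a saddle followed by its mirror image. The topology changes, but almost every orbit leaves the box exactly where it did before. The new flow is therefore a special flow over the same automorphism, with an unbounded roof.

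The singular set of this roof has no relation to the stable and unstable foliations, which causes two difficulties. First, an orbit might suffer long delays too often. We exclude this by moving the plug within a finite-dimensional family. Second, we need cancellation at high frequencies for a very irregular roof. We obtain it from a random smooth time change.

The mirror construction goes back to Wilson \cite{Wilson}. Volume-preserving plugs that perform surgery appear in Kuperberg \cite{Kuperberg}, and round surgery is due to Asimov \cite{Asimov}. Our control of the delays is a parameter exclusion in the spirit of \cite{BC}. The reduction of mixing to twisted operators follows \cite{Pollicott,Dolgopyat}. Generic exponential mixing was proved in other settings in \cite{Dolgopyat2,Tsujii}, and second moments are used to prove almost sure mixing in \cite{DKK}. Torus extensions were proposed as a way to raise the dimension in \cite{JZ}.

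\begin{remark}
We do not show that the zeros can be removed on every manifold of Euler characteristic zero. In particular, we obtain no nowhere-vanishing example on $S^3$. Our fields depend on parameters chosen outside a null set, and the mixing rate is not explicit.
\end{remark}

\paragraph{Notation.}
A \emph{volume} is a smooth positive density, and $\T=\R/\Z$. Corners of manifolds are introduced or rounded without comment. The constants $C,c>0$ may change from line to line. We use Moser's theorem in the following form \cite{Moser,BMPR}: on a compact connected manifold, possibly with boundary, two volumes of equal mass differ by a diffeomorphism isotopic to the identity.

\paragraph{Organization of the paper.}
Section~\ref{sec:seed} describes the seed flow. Section~\ref{sec:plugs} introduces delay plugs, and Section~\ref{sec:surgery} shows that their topology can be prescribed. Section~\ref{sec:topology} identifies the manifolds obtained from the seed. Section~\ref{sec:position} controls the delays, and Section~\ref{sec:mixing} proves a general mixing theorem for singular roofs. Section~\ref{sec:completion} completes the proofs.

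\section{The seed suspension}\label{sec:seed}

\subsection{The base map and its coding}

Fix $d\ge3$. Let $A\in SL(d-1,\Z)$ be block diagonal, with blocks $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and, if $d$ is even, one companion matrix of $x^3-x-1$. Then $A$ is hyperbolic. The seed flow is generated by $\partial_t$ on
\[
M_0=(\T^{d-1}\times\R)\big/\bigl((z,t+1)\sim(Az,t)\bigr),
\]
and preserves $dz\,dt$.

In a shift space, the \emph{cylinder of radius $k$} about $\omega$ consists of the sequences that agree with $\omega$ on $[-k,k]$.

\begin{proposition}[see \cite{Bowen}]
There are a mixing two-sided subshift of finite type $(\Sigma,\sigma)$, an invariant Markov measure $\mu$ and a map $\pi:\Sigma\to\T^{d-1}$ such that $\pi\sigma=A\pi$, the measure $\pi_*\mu$ is Lebesgue measure, and the following hold.
\begin{enumerate}[label=\textup{(M\arabic*)}]
\item A cylinder of radius $k$ projects to a set of diameter at most $Ce^{-ck}$.
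\item A nonempty cylinder of length $n$ has measure at least $e^{-Cn}$. In particular, there are at most $e^{Cn}$ of them on a given interval.
\item If $u,v\ge0$ depend on the coordinates $\le j$ and $>j$ respectively, then $\mu(uv)\le C\mu(u)\mu(v)$.
\item For large $m$, the law of $m$ consecutive coordinates, given all the others, is at most $C$ times their unconditional law.
\end{enumerate}
\end{proposition}

Here $\mu$ is the Parry measure of a Markov partition. Properties (M2)--(M4) hold for every stationary mixing Markov chain with finitely many states.

\subsection{Admissible roof functions}

\begin{definition}
A function $r:\Sigma\to(0,\infty]$ with $\inf r>0$ is an \emph{admissible roof} if, for some $c,\kappa,C>0$,
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item $\mu(e^{cr})<\infty$;
\item $e^{-\kappa r}$ is H\"older continuous;
\item $\sum_{j=0}^{n-1}\min\{r(\sigma^j\omega),\,j,\,n-j\}\le Cn$ for every $\omega\in\Sigma$ and $n\ge1$.
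\end{enumerate}
\end{definition}

The first two conditions allow logarithmic singularities. The third limits how often an orbit can approach them.

\section{Delay plugs}\label{sec:plugs}

\subsection{Definition and insertion}

Let $N$ be a compact $(d-1)$-manifold with no closed component, equipped with a volume $dx$.

\begin{definition}
A \emph{delay plug}, or \emph{plug}, over $N$ is a compact $d$-manifold $W$ with a smooth divergence-free field for some volume. A neighborhood of $\partial W$ is identified with a neighborhood of the boundary in $N\times[0,1]$, and there the field and volume are $\partial_t$ and $dx\,dt$. An orbit from $N\times\{0\}$ to $N\times\{1\}$ is called \emph{crossing}. We require the following.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item Almost every point of $W$ lies on a crossing orbit. A crossing orbit that starts at $(x,0)$ ends at $(x,1)$.
\item The transit time $\tau:N\to(0,\infty]$ satisfies $\int_Ne^{c\tau}dx<\infty$ for some $c>0$.
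\item There is a finite union $\Gamma\subset\intr W$ of points and embedded circles that contains all the zeros. For each neighborhood of $\Gamma$, the total time that a crossing orbit spends outside it is uniformly bounded.
\end{enumerate}
\end{definition}

A \emph{flow box} is an embedding of $N\times[0,\eta]$ that takes $\partial_t$ to the given field. An invariant volume restricts to the product of $dt$ with a volume on $N$, called the flux. If the flux is a constant multiple of $dx$, we can \emph{insert} the plug: we replace the box by $W$ and rescale the field and volume of $W$ by constants. The result is a smooth volume-preserving flow. A passage of duration $\eta$ through $x$ is replaced by one of duration $\eta\tau(x)$ with the same endpoints.

\begin{lemma}\label{lem:nest}
Inserting a plug into a flow box in $\intr W\setminus\Gamma$ turns the plug $W$ into another plug over $N$. Its exceptional set $\Gamma$ is the union of the two exceptional sets.
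\end{lemma}

\begin{proof}
By (P3), a crossing orbit of $W$ passes through the box a bounded number of times. The map from its starting point to its $j$th passage is injective and preserves flux where defined. So each of the boundedly many added delays has an exponential moment, and (P2) follows from H\"older's inequality. In particular, almost every crossing orbit still crosses. Properties (P1) and (P3) now follow from the same properties of the two plugs.
\end{proof}

\begin{lemma}\label{lem:lip}
For every plug there is $\kappa>0$ such that $e^{-\kappa\tau}$ is Lipschitz on $N$.
\end{lemma}

\begin{proof}
Orbits leave only through $N\times\{1\}$, and do so transversally. Hence $\tau:N\to(0,\infty]$ is continuous, and smooth where it is finite. There Gronwall's inequality gives $|d\tau|\le Ce^{\kappa\tau}$ for some $\kappa>0$. The continuous function $e^{-\kappa\tau}$ thus has bounded derivative off its zero set.
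\end{proof}

\subsection{Positioning flow boxes}

We use Gromov's theorem on directed embeddings.

\begin{proposition}[{\cite[2.4.5]{Gromov}, \cite[\S2.2]{EM}}]\label{prop:gromov}
Let $V$ be an open manifold embedded with positive codimension in $W$, and let $\mathcal A$ be an open set of tangent planes to $W$ of dimension $\dim V$. If the field $TV$ is homotopic, through plane fields along $V$, to one with values in $\mathcal A$, then the embedding is isotopic to one whose tangent planes lie in $\mathcal A$.
\end{proposition}

\begin{lemma}\label{lem:box}
Let $X$ be a field on a $d$-manifold $W$ whose zeros lie in a finite union $\Gamma$ of points and circles. Every embedding $N\times[0,1]\to\intr W$ is isotopic to a thin flow box disjoint from $\Gamma$, up to reversing the interval over some components of $N$. No reversal is needed if $N$ is a product with a disc of positive dimension.
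\end{lemma}

\begin{proof}
The manifold $N$ has a spine of dimension at most $d-2$. Move the spine off $\Gamma$ by general position, and shrink the embedding toward it. Since $S^{d-1}$ is $(d-2)$-connected, the normal field of $N$ is homotopic to $X$ through nonzero fields along $N$. Apply Proposition~\ref{prop:gromov} in $\intr W\setminus\Gamma$ to $N$ with an open collar added, taking for $\mathcal A$ the hyperplanes transverse to $X$. Flowing the resulting transversal for a short time gives the box, by uniqueness of tubular neighborhoods. For the last assertion, a reversal of the interval combined with a reflection of the disc is isotopic to the identity.
\end{proof}

If $N$ is a disc bundle, we may also shrink its fibres and apply Moser's theorem to make the flux a constant multiple of any given volume. We do this without further comment.

\subsection{The doubled saddle}\label{sec:saddle}

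Let $Z$ be a closed connected manifold. Let $E=E_-\oplus E_+$ be a Euclidean vector bundle over $Z$ with summands of ranks $p,q\ge1$ and total space of dimension $d$. Write $(u,v)$ for the fibre coordinates. Give $E$ the product of a volume on $Z$ with Lebesgue measure on the fibres. Let $Y$ be a divergence-free field on $E$ whose flow consists of vector bundle automorphisms preserving both summands. For small $\varepsilon>0$, the divergence-free field
\[
X=-q\,u\cdot\partial_u+p\,v\cdot\partial_v+\varepsilon Y
\]
satisfies
\begin{equation}\label{eq:saddle}
\tfrac{d}{dt}|u|\le-\tfrac12|u|,\qquad \tfrac{d}{dt}|v|\ge\tfrac12|v|.
\end{equation}
From $\{|u|\le1,\ |v|\le1\}$ delete the orbit segments that enter with $|v|>1/2$, and call the rest $B$. Its boundary consists of the entrance
\[
N_E=\{|u|=1,\ |v|\le1/2\},
\]
an exit contained in $\{|v|=1\}$, and a side made of orbit segments.

Glue $(B,X)$ to a second copy $(B,-X)$ by the identity of the exit, using flow coordinates. The fluxes agree, so the field and volume on the double are smooth. Near $\partial N_E$ the transit time is smooth. Extend it from there to a smooth positive function $T$ on $N_E$. Flow coordinates, with time divided by $T$, identify a neighborhood of the boundary of the double with one in $N_E\times[0,1]$. Multiply the field by a positive function that equals $T$ near the boundary, and divide the volume by the same function. Call the result $\mathcal D(E,Y)$.

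\begin{lemma}\label{lem:double}
The double $\mathcal D(E,Y)$ satisfies \textup{(P1)} and \textup{(P2)}. Its orbits spend bounded time outside any neighborhood of the two copies of $Z$. In particular, it is a plug if $Z$ is a point or a circle.
\end{lemma}

\begin{proof}
An orbit retraces in the second copy its path through the first. By \eqref{eq:saddle}, every point with $u\ne0$ and $v\ne0$ lies on a crossing orbit, and $\tau\le C\log(1/|v|)$ on $N_E$. The remaining claims also follow from \eqref{eq:saddle}.
\end{proof}

\section{Smooth volume-preserving surgery}\label{sec:surgery}

\subsection{Surgeries inside a plug}

In dimension three, a \emph{round surgery} removes the interiors of two disjoint parametrized solid tori $S^1\times D^2$ and identifies their boundaries by the parametrizations.

\begin{proposition}\label{prop:surgery}
Each of the following operations, in $M_0$ or in the interior of a plug, can be performed by inserting a plug.
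\begin{enumerate}[label=\textup{(\roman*)}]
\item Surgery on a framed sphere of dimension $k$, where $0\le k\le d-2$. This adds two points to $\Gamma$.
\item Round surgery, when $d=3$. This creates no zeros.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), let $Z$ be a point, $Y=0$, $p=k+1$ and $q=d-k-1$. Then $N_E=S^k\times D^q$, and $B$ is a collar of $N_E$ with one $p$-handle attached. Inserting the double replaces $S^k\times D^{q+1}$ by $D^{k+1}\times S^q$ with the product framing. Lemma~\ref{lem:box} turns the given framed neighborhood into a flow box, and Lemma~\ref{lem:nest} applies.

For (ii), take $Z=S^1$ with coordinate $\theta$, the trivial bundle with $p=q=1$, and $Y=\partial_\theta$. The field has no zeros. As a manifold with parametrized boundary, the double is, up to isotopy, the product of $S^1$ with the two-dimensional double. The latter replaces $S^0\times D^2$ by $D^1\times S^1$, so the insertion is a round surgery.
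\end{proof}

For a manifold $W$ with boundary identified with $\partial(N\times[0,1])$, let $\widehat W$ be the closed manifold $W\cup_\partial(N\times[0,1])$. For the rest of this section, fix a connected oriented $N$ with nonempty boundary. A \emph{filling} is a compact connected $W$ with boundary $\partial(N\times[0,1])$. This boundary is connected, so an orientable filling has a preferred orientation. Call a filling \emph{good} if it carries a plug over $N$ with $\Gamma$ finite. Let $\mathfrak N_d$ and $\Omega_d$ be the unoriented and oriented cobordism groups.

\begin{lemma}\label{lem:cob}
Let $W'$ be good and let $W$ be a filling. Suppose that both are orientable and $[\widehat W]=[\widehat W']$ in $\Omega_d$, or that $W$ is non-orientable and $[\widehat W]=[\widehat W']$ in $\mathfrak N_d$. Then $W$ is good.
\end{lemma}

\begin{proof}
There is a connected cobordism from $W'$ to $W$ relative to the boundary, orientable in the first case. Order its handles by index and cancel those of index $0$ and $d+1$. The handles of index at most $d-1$ give surgeries covered by Proposition~\ref{prop:surgery}(i).

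The level reached after them is obtained from $W$ by surgeries on $0$-spheres. It is thus a connected sum of $W$ with $S^{d-1}$-bundles over $S^1$. These bundles are trivial in the orientable case. If $W$ is non-orientable, they can be made trivial by sliding one foot of each handle around an orientation-reversing loop. Each summand $S^1\times S^{d-1}$ is then removed by a surgery on a circle, which is allowed because $d\ge3$.
\end{proof}

\subsection{Changing the cobordism class}

Call a bundle $E=E_-\oplus E_+$ as in Section~\ref{sec:saddle} \emph{split}. Call it \emph{of complex type} if its structure group is reduced to $U(p/2)\times U(q/2)$ extended by simultaneous conjugation. Let $P(E\oplus1)$ be the bundle of projective closures of the fibres. Lines, projective spaces and blow-ups are complex for bundles of complex type, and real otherwise.

\begin{proposition}\label{prop:generators}
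The manifolds $P(E\oplus1)$ with $E$ split generate $\mathfrak N_d$. The orientable ones with $E$ of complex type generate $\Omega_d$.
\end{proposition}

\begin{proof}
This is read off from the classical generators. Note first that the product of $P(E\oplus1)$ with a closed manifold has the same form.

By Dold \cite{Dold}, the ring $\mathfrak N_*$ is generated by the spaces $\mathbb{RP}^{2k}$ and by manifolds $S^m\times_{\Z/2}\CP^n$ with $n\ge2$, where $\Z/2$ acts on $\CP^n$ by conjugation. These have the required form.

By Wall \cite{Wall}, the torsion of $\Omega_*$ is spanned by hypersurfaces dual to $w_1$ in products of the following manifolds: those Dold manifolds, their mapping tori under a reflection of $S^m$, and the spaces $\CP^{2^j}$ with $j\ge1$. Each such product is a $\CP^n$-bundle with $n\ge2$ whose structure group is generated by conjugation. The fibre is simply connected, so $w_1$ comes from the base. The dual hypersurface can therefore be taken to be the restriction of the bundle to a hypersurface of the base.

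By Milnor and Novikov (see \cite[Chapter~IX]{Stong}), $\Omega_*$ modulo torsion is a polynomial ring with one generator in each dimension $4k$. A class can serve as this generator when its characteristic number $s_k$ is $\pm l$ if $2k+1$ is a power of a prime $l$, and $\pm1$ otherwise. This value is the greatest common divisor of the numbers $\binom{2k+1}{i}$ over the proper divisors $i$ of $2k+1$. For $i=1$ the number is $s_k(\CP^{2k})$. For $i>1$ it is $-s_k(H_{i,j})$, where $j=2k+1-i$ and $H_{i,j}\subset\CP^i\times\CP^j$ is the Milnor hypersurface. This hypersurface is the projectivization over $\CP^i$ of the sum of a bundle of rank $i$ and a trivial bundle of rank $j-i\ge2$. So it has the required form.
\end{proof}

\begin{lemma}\label{lem:blowup}
For every split bundle $E$ there is a plug $U$ over $N_E$, with $\Gamma$ finite, such that $\widehat U$ is cobordant to $P(E\oplus1)$. If $E$ is of complex type and $P(E\oplus1)$ is orientable, then $U$ is orientable and either oriented class $\pm[P(E\oplus1)]$ can be obtained.
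\end{lemma}

\begin{proof}
Lift the gradient of a Morse function on $Z$ by a connection that respects the structure group and is trivial near the critical points. Near each critical point add a constant diagonal matrix with distinct real entries, cut off by a bump function on $Z$. In the complex case the matrix is diagonal over $\mathbb C$. Finally add a function on $Z$ times the fibrewise Euler field, so that the divergence vanishes. This defines $Y$.

Let $U$ be $\mathcal D(E,Y)$ with $Z$ blown up in one of the two halves. We choose the radial coordinate of the blow-up to fit the volume. Put $k=1$ in the real case and $k=2$ in the complex case. Identify $e\in E\setminus Z$ with the point
\[
w=|e|^{(p+q)/k-1}e
\]
of the tautological line bundle. Then $|e|^{p+q-1}d|e|$ is a constant multiple of $|w|^{k-1}d|w|$, so the volume extends smoothly and positively. A linear map $L$ between fibres that stretches the line of $w$ by a factor $\lambda$ acts by $w\mapsto\lambda^{(p+q)/k-1}Lw$. Since $\lambda$ is a smooth function of the line, the flow extends smoothly too. Crossing orbits are unchanged, so (P1) and (P2) hold.

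Let $\Gamma$ consist of the critical points in one half and the coordinate lines over them in the blown-up half. It contains all the zeros. A gradient line in $Z$ spends bounded time outside any neighborhood of the critical points, and makes a bounded number of excursions from them. Over a small neighborhood of a critical point, the line of $e$ follows the projective flow of a diagonal matrix with distinct entries. This is again the gradient flow of a Morse function, whose critical points are the coordinate lines. Together with Lemma~\ref{lem:double}, this gives (P3).

Before the blow-up, the closed-up double bounds $B\times[0,1]$. The blow-up changes its class by that of the disc bundle of $E$ glued to its own blow-up, and this manifold is $P(E\oplus1)$. In the oriented case the two halves carry opposite orientations, so the two choices of half give opposite signs.
\end{proof}

\begin{theorem}\label{thm:filling}
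Every filling is good.
\end{theorem}

\begin{proof}
The filling $N\times[0,1]$ is good. Suppose that $W'$ is good and $E$ is split. The sphere bundle $S(E\oplus\R)$ bounds its disc bundle, so $W'\#S(E\oplus\R)$ is good by Lemma~\ref{lem:cob}. It contains a copy of $N_E\times[0,1]$, which Lemma~\ref{lem:box} turns into a flow box. Insert the plug of Lemma~\ref{lem:blowup}. We obtain a good filling whose class differs from that of $W'$ by $[P(E\oplus1)]$. In the oriented case it is orientable, and either sign is available.

By Proposition~\ref{prop:generators}, good fillings therefore realize every class of $\mathfrak N_d$, and orientable good fillings realize every class of $\Omega_d$. Lemma~\ref{lem:cob} finishes the proof.
\end{proof}

\section{Identification of the surgered manifolds}\label{sec:topology}

Several disjoint flow boxes, thinned to a common length, count as one box over a disconnected $N$.

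\begin{proposition}\label{prop:all}
Every closed connected $d$-manifold $M$ is obtained from $M_0$ by inserting a plug with finitely many zeros.
\end{proposition}

\begin{proof}
Isotope $A$ to be the identity on a ball $D$ about $0$, and put $P=\T^{d-1}\setminus\intr D$. This identifies $M_0$ with the union of $D\times S^1$ and a mapping torus of $P$. We let the isotopy take place during $1/2\le t\le1$, so that $P\times[0,\eta]$ is a flow box for small $\eta$.

By Proposition~\ref{prop:surgery}(i), applied inside the open tube $\intr D\times S^1$, a plug replaces this tube by $\partial D\times D^2$. In the new manifold, the closure of the complement of $P\times[0,\eta]$ is
\[
H=(P\times[\eta,1])\cup_{\partial P\times[\eta,1]}(\partial P\times D^2)\cong P\times[0,1].
\]
The torus $\T^{d-1}$ embeds as a two-sided hypersurface in $\R^d$, so $H$ embeds in $M$. Put $W=M\setminus\intr H$. It is connected because $\partial H$ is connected, and its boundary is $\partial H=\partial(P\times[0,\eta])$. By Theorem~\ref{thm:filling} it carries a plug over $P$ with finitely many zeros. Inserting this plug gives $H\cup W=M$.
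\end{proof}

\begin{proposition}\label{prop:three}
Let $d=3$ and let $V$ be a closed connected orientable surface. Then $V\times\T$ is obtained from $M_0$ by inserting a plug without zeros.
\end{proposition}

\begin{proof}
We first pass from $M_0$ to $V\times\T$ by round surgeries. The manifold $M_0$ is the $0$-surgery on the figure-eight knot, whose monodromy is $A$; see \cite[Chapter~5]{BZ}. Hence $M_0$ contains a framed knot $K_1$ on which surgery gives $S^3$. Let $K_2$ be a $0$-framed unknot in a ball disjoint from $K_1$. The exterior of $K_1\cup K_2$ is the connected sum of the exterior of $K_1$ with a solid torus, in which the longitude of $K_2$ bounds a disc.

Round surgery on $K_1\cup K_2$ glues this solid torus to the exterior of $K_1$ and matches the two longitudes. The gluing produces $S^3$, and the connected sum tube now has both ends on this sphere. Orient the parametrizations so that the result is orientable. It is then $S^2\times S^1$. Adding a handle to the surface factor, multiplied by $S^1$, is also a round surgery. So further round surgeries give $V\times\T$.

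It remains to place all these surgeries in one flow box. Take a Heegaard splitting of $M_0$. One handlebody is $N\times[0,1]$ for a planar surface $N$, and by Lemma~\ref{lem:box} we may assume that it is a flow box. Regard it as a trivial plug. The other handlebody is a regular neighborhood of a graph. At each stage the next link can be isotoped off this graph, and hence into the interior of the plug. Proposition~\ref{prop:surgery}(ii) and Lemma~\ref{lem:nest} then apply.
\end{proof}

\section{A generic position for the plug}\label{sec:position}

Fix a plug over $N$ with transit time $\tau$. Fix also a compact set $S\subset\intr N$ whose interior contains the support of $\tau-1$. In this section $\Prob$ and $\Ex$ refer to Lebesgue measure on a cube of parameters, and $|E|$ is the volume of a set $E\subset N$.

\subsection{A family of displacements}

\begin{lemma}\label{lem:family}
For every $K\ge1$ there are constants $D,K_1,C_K$ and a smooth family $(g_a)_{a\in[0,1]^D}$ of volume-preserving diffeomorphisms of $N$ with the following properties. Each $g_a$ is isotopic to the identity with support in $\intr N$, and $\tau\circ g_a=1$ off $S$. For every measurable $E\subset N$,
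\begin{align}
\Prob(g_ax\in E)&\le C_K|E|,\label{eq:one}\\
\Prob(g_ax_1,\dots,g_ax_{K_1}\in E)&\le C_K\,\delta^{-C_K}|E|^K,\label{eq:many}
\end{align}
whenever $x\in S$ and the points $x_1,\dots,x_{K_1}\in S$ are $\delta$-separated, with $\delta\le1$.
\end{lemma}

\begin{proof}
Cover $S$ by balls $B_1,\dots,B_J$ such that each $3B_j$ lies in a volume-preserving chart of $\intr N$. By compactness there are $c_K>0$ and finitely many orthonormal frames of $\R^{d-1}$ with this property: any $K^2$ unit vectors have all their coordinates at least $c_K$ in modulus in one of the frames.

For each ball and each frame, compose the $d-1$ shears
\[
y_i\longmapsto y_i+p_i(y_{i+1}),\qquad i\in\Z/(d-1)\Z,
\]
where $p_i$ is a polynomial of degree less than $K$ with coefficients in $[0,\varepsilon]$. Each shear is a Hamiltonian map in the $(y_i,y_{i+1})$-planes, and we cut off its Hamiltonian between $2B_j$ and $3B_j$. Let $g_a$ be the composition over all balls and frames, with $\varepsilon a$ the list of all coefficients. For small $\varepsilon$, every partial composition is $C^1$-close to the identity.

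Put $K_1=KJ$. Among $K_1$ separated points, some $K$ lie in one ball. Choose a frame adapted to their differences. In this frame each coordinate of the $K$ points is $c\delta$-separated, and this persists along the composition. Fix all coefficients except those belonging to this ball and frame. Given the earlier shears, the $i$th shear makes the $i$th coordinates of the $K$ points an affine function of the coefficients of $p_i$. Its matrix is a Vandermonde matrix with determinant at least $(c\delta)^{K^2}$ in modulus. After the $d-1$ shears, the $K$ points thus have joint density at most $C_K\delta^{-C_K}$. The remaining factors preserve volume, which proves \eqref{eq:many}. Varying only the constant coefficients proves \eqref{eq:one}.
\end{proof}

\subsection{Bounding the accumulated delay}

Let $\psi$ be a smooth volume-preserving embedding of a closed ball $O\subset\T^{d-1}$ into $N$. Let $\Delta\subset\Sigma$ be a cylinder with $\pi(\Delta)\subset\intr O$. Put
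\begin{equation}\label{eq:taua}
\tau^a=\tau\circ g_a\circ\psi\circ\pi\ \text{ on }\Delta,\qquad \tau^a=0\ \text{ off }\Delta .
\end{equation}

\begin{proposition}\label{prop:recurrence}
If $K$ is large enough, depending only on the plug and on the coding of $A$, then $\tau^a$ satisfies \textup{(R1)--(R3)} for almost every $a$.
\end{proposition}

\begin{proof}
Conditions (R1) and (R2) follow from (P2) and Lemma~\ref{lem:lip}. We prove (R3). Below, $L$ is a large power of two. Fix $c_0>0$ with $|\{\tau\ge L-1\}|\le Ce^{-c_0L}$. Fix an integer $b$ such that $2^{-bL}$, and the diameter in (M1) for radius $bL$, are both $O(e^{-2\kappa L})$. Neither $c_0$ nor $b$ depends on $K$.

Divide $[0,1]^D$ into dyadic \emph{$L$-cubes} of side $2^{-bL}$. Given $(\omega,a)$, call $j\in\Z$ an \emph{$L$-deep} site if $\tau^{a'}(\omega')\ge L$ for some $a'$ in the $L$-cube of $a$ and some $\omega'$ in the cylinder of radius $bL$ about $\sigma^j\omega$. This depends only on that cube and on the coordinates in the \emph{window} $[j-bL,j+bL]$. By Lemma~\ref{lem:lip},
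\begin{equation}\label{eq:deep}
\tau^a(\sigma^j\omega)\ge L\ \Longrightarrow\ j\text{ is $L$-deep}\ \Longrightarrow\ \tau^a(\sigma^j\omega)\ge L-1 .
\end{equation}
Hence \eqref{eq:one} gives, for every $\omega$ and $j$,
\begin{equation}\label{eq:deepprob}
\Prob(j\text{ is $L$-deep})\le Ce^{-c_0L}.
\end{equation}

\emph{Step 1: periodic points.} The map $A^p$ has at most $e^{Cp}$ fixed points. By \eqref{eq:one} and the Borel--Cantelli lemma, there is $C_1$ such that for almost every $a$,
\begin{equation}\label{eq:periodic}
\tau(g_a\psi z)\le C_1p+C(a)\qquad\text{whenever }z\in O,\ p\ge1,\ A^pz=z .
\end{equation}

\emph{Step 2: one scale.} We find $K_2$, independent of $a$, such that for almost every $a$ and all large $L$,
\begin{equation}\label{eq:onescale}
\text{for every $\omega$, at most $K_2$ of any $4bL+1$ consecutive sites are $L$-deep.}
\end{equation}
Choose one sequence $\omega$ in each cylinder on $[-bL,(b+1)L]$. There are at most $e^{C_2L}$ of them, with $C_2$ independent of $K$. Put $\varepsilon_1=1/C_K$. Consider the event that one of these sequences has $K_1$ deep sites $j\in[0,L]$ whose points $A^j\pi\omega$ are $e^{-\varepsilon_1L}$-separated. By \eqref{eq:many} and \eqref{eq:deep}, its probability is at most
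\[
C(L+1)^{K_1}e^{(C_2+1-c_0K)L}.
\]
Take $K\ge(C_2+2)/c_0$. For almost every $a$, the event then occurs for only finitely many $L$.

Suppose that $L$ is large and that some sequence has $K_1$ deep sites in $[0,\varepsilon_2L]$, where $\varepsilon_2\le1$. The chosen sequence in its cylinder has the same deep sites. Two of the corresponding points, $z$ and $A^pz$ with $1\le p\le\varepsilon_2L$, must be within $e^{-\varepsilon_1L}$ of each other. The matrices $(A^p-I)^{-1}$ are uniformly bounded, so $A^p$ has a fixed point $z_*\in O$ within $Ce^{-\varepsilon_1L}$ of $z$. Lemma~\ref{lem:lip} and \eqref{eq:deep} give
\[
\tau(g_a\psi z_*)\ge\min\{1,\varepsilon_1/\kappa\}L-C.
\]
This contradicts \eqref{eq:periodic} if $C_1\varepsilon_2<\min\{1,\varepsilon_1/\kappa\}$. Shifting and covering by intervals of length $\varepsilon_2L$ proves \eqref{eq:onescale}.

\emph{Step 3: all scales.} Summing \eqref{eq:onescale} over the scales would give only $Cn\log n$ in (R3). We remove the logarithm by an exponential moment.

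Fix a power of two $R\ge4$ with $bD\le c_0R/4$. Put $L_k=L_0R^k$, where $L_0$ is a large power of two. For a finite word $w$, let
\[
U_k(w)=\sum_{i\le k}L_i\cdot\#\{L_i\text{-deep sites whose window lies in }w\}.
\]
Put $\beta=c_0/(24K_2)$ and $\cZ_k(n)=\sum_{|w|=n}\mu[w]\,e^{\beta U_k(w)}$. Among words of length $2bL_{k+1}+1$, let $\theta_k(a)$ be the fraction of this sum that comes from words whose central site is $L_{k+1}$-deep. The weights $e^{\beta U_k(w)}$ depend on $a$ only through its $L_k$-cube. Summing \eqref{eq:deepprob} over these cubes gives
\[
\Ex\,\theta_k\le 2^{bDL_k}\,Ce^{-c_0L_{k+1}}\le Ce^{-3c_0L_{k+1}/4}.
\]
So for almost every $a$ we have $\theta_k\le e^{-c_0L_{k+1}/2}$ for all large $k$. Fix such an $a$ that also satisfies \eqref{eq:onescale}.

Let $k$ be large, and suppose that $\cZ_k(n)\le e^{np_k}$ for all $n$. In a word of length $n$, select a maximal family of disjoint $L_{k+1}$-deep windows, say $t$ of them. By \eqref{eq:onescale}, the word contains at most $K_2t$ deep windows of this scale. Cut the word at the $2t$ ends of the selected windows. Again by \eqref{eq:onescale}, the windows of smaller scales broken by one cut have total weight at most $C(a)+2K_2L_k\le K_2L_{k+1}$. Therefore
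\[
U_{k+1}(w)\le 3K_2L_{k+1}t+\sum_{\text{pieces }w'}U_k(w').
\]
Now sum over the positions of the selected windows and use (M3) at each cut. Every selected piece contributes a factor $\theta_k$, so
\[
\cZ_{k+1}(n)\le e^{np_k}\sum_{t}\binom nt\bigl(C^2e^{3\beta K_2L_{k+1}}\theta_k\bigr)^t
\le e^{np_k}\bigl(1+e^{-c_0L_{k+1}/4}\bigr)^n .
\]
We may thus take $p_{k+1}=p_k+e^{-c_0L_{k+1}/4}$. The induction starts at any large $k$, because $U_k(w)\le2L_k|w|$. Hence $\sup_kp_k<\infty$, and (M2) gives
\[
U_k(w)\le C(a)|w|\qquad\text{for all $k$ and $w$.}
\]

Finitely many choices of $L_0$ cover all large powers of two. Suppose that the term $x=\min\{\tau^a(\sigma^j\omega),j,n-j\}$ is large, and let $L$ be the largest power of two with $(b+1)L\le x$. Then $j$ is $L$-deep, its window lies in $[0,n-1]$, and $x\le2(b+1)L$. Summing over $j$ proves (R3).
\end{proof}

\section{Exponential mixing under an admissible roof}\label{sec:mixing}

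We define two random smooth functions on $\T^{d-1}$. For each $j\ge3$ choose a maximal $e^{-j}$-separated set. At each of its points place a rescaled standard nonnegative bump function. It equals $e^{-j^{3/2}}$ on the ball of radius $2e^{-j}$ and vanishes outside the ball of radius $3e^{-j}$. List all these bumps as $(\rho_\lambda)$. Then $\sum_\lambda\|\rho_\lambda\|_{C^k}<\infty$ for every $k$. Put
\[
\rho=\sum_\lambda\xi_\lambda\rho_\lambda,\qquad \zeta=\sum_\lambda\xi'_\lambda\rho_\lambda,
\]
where the coefficients are independent, with a common density that is smooth on $\R$ and supported in $[0,1]$. We regard $\rho_\lambda$, $\rho$ and $\zeta$ also as functions on $\Sigma$. In this section $\Ex$ is the expectation over the coefficients.

\begin{theorem}\label{thm:mixing}
Let $r$ be an admissible roof. For almost every $(\rho,\zeta)$ the following holds, with $\bar r=r+\rho$. Let $M$ be a closed manifold, let $\Phi^t$ be a smooth flow on $M\times\T$ commuting with the rotations of $\T$, and let $\iota:\Sigma\to M$ be H\"older. Assume that
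\[
\Phi^{\bar r(\omega)}(\iota\omega,\theta)=(\iota\sigma\omega,\theta+\zeta(\omega))\qquad\text{for almost every }\omega .
\]
Assume also that $(\omega,\theta,u)\mapsto\Phi^u(\iota\omega,\theta)$ sends the normalized measure $d\mu\,d\theta\,du$ on $\{0\le u<\bar r(\omega)\}$ to a volume $\nu$. Then $\Phi^t$ is exponentially mixing with respect to $\nu$.
\end{theorem}

The proof occupies the rest of the section.

\subsection{The Laplace transform}

Fix $\ell\in\Z$. Let $f,g$ be smooth complex functions whose dependence on $\theta$ is through the factors $e^{2\pi i\ell\theta}$ and $e^{-2\pi i\ell\theta}$. Assume that $\int f\,d\nu=0$ and $\|f\|_{C^1},\|g\|_{C^1}\le1$. Put
\[
\cC(t)=\int f\,(g\circ\Phi^t)\,d\nu,\qquad
\widehat\cC(s)=\int_0^\infty e^{-st}\cC(t)\,dt,\qquad
\Lambda=2+|\operatorname{Im}s|+|\ell| .
\]
Write $f(\omega,u)=f(\Phi^u(\iota\omega,0))$, and similarly for $g$. Define
\[
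F(\omega)=\int_0^{\bar r(\omega)}e^{su}f(\omega,u)\,du,\qquad
G(\omega)=\int_0^{\bar r(\omega)}e^{-sv}g(\omega,v)\,dv .
\]
For small $\operatorname{Re}s>0$, cutting each orbit at its returns to the base gives
\begin{equation}\label{eq:laplace}
\mu(\bar r)\,\widehat\cC(s)=H_0(s)+\sum_{n\ge0}\mu\Bigl(F\cdot\prod_{0\le j<n}e^{-s\bar r-2\pi i\ell\zeta}\circ\sigma^j\cdot G\circ\sigma^n\Bigr).
\end{equation}
Here $H_0(s)=-\mu\bigl(\int_0^{\bar r}\!\int_0^ue^{s(u-v)}f(\cdot,u)g(\cdot,v)\,dv\,du\bigr)$. By (R1), it is holomorphic and bounded in a strip about the imaginary axis.

For a function $\phi$ on $\Sigma$, let $\phi_k(\omega)$ be its infimum over the cylinder of radius $k$ about $\omega$. Put
\[
\bar r^{[k]}=r_k+\sum_\lambda\xi_\lambda(\rho_\lambda)_k,\qquad
\zeta^{[k]}=\sum_\lambda\xi'_\lambda(\rho_\lambda)_k,\qquad
T^{[k]}=\bar r^{[k]}+\zeta^{[k]}.
\]
These functions increase with $k$. Define $F^{[k]}$ and $G^{[k]}$ by replacing the upper limit by $\bar r^{[k]}$, and replacing $\omega$ in the integrand by a chosen point of its cylinder of radius $k$. For $|\operatorname{Re}s|$ small,
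\begin{equation}\label{eq:trunc}
\|\bar r+\zeta-T^{[k]}\|_{L^4}+\|F-F^{[k]}\|_{L^4}+\|G-G^{[k]}\|_{L^4}\le Ce^{-c_*k}
\end{equation}
with some $c_*>0$. Indeed, (R2) gives $r-r_k\le Ce^{\kappa r-ck}$, and $\Phi^u$ has Lipschitz constant at most $Ce^{Cu}$. So each difference is at most $Ce^{Cr-ck}$. It is also at most $C(1+r)e^{|\operatorname{Re}s|r}$. Take a geometric mean with small weight on the first bound, and use (R1).

By (R1) and (M2) we have $r_k\le C(k+1)$. Hence (R3) implies, everywhere on $\Sigma$,
\begin{equation}\label{eq:budget}
\sum_jT^{[k_j]}\circ\sigma^j\le Cn,
\end{equation}
whenever the sites $j$ are distinct and the intervals $[j-k_j,j+k_j]$ all lie in one interval of length $n$.

\subsection{A renewal formula}

Fix small $\gamma,\delta>0$ and a large integer $m$. We work in the region
\begin{equation}\label{eq:region}
|\operatorname{Re}s|<\gamma,\qquad \Lambda<e^{\delta m}.
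\end{equation}
\emph{Block $i$} consists of the coordinates $im,\dots,im+m-1$. In the $n$th term of \eqref{eq:laplace}, put $q=\lfloor n/m\rfloor$. For $0\le i\le q$, let $h_i$ be the product of the factors with $j$ in block $i$. The last product $h_q$ is incomplete. Attach $h_i$ to block $i$, the factor $F$ to block $0$, and $G\circ\sigma^n$ to block $q$.

Let $h_i^{(k)}$ be obtained from $h_i$ by using $\bar r^{[km]}$ and $\zeta^{[km]}$. Expand
\[
h_i=\sum_{k\ge1}h_{i,k},\qquad h_{i,1}=h_i^{(1)},\qquad h_{i,k}=h_i^{(k)}-h_i^{(k-1)}\quad(k\ge2).
\]
The term $h_{i,k}$ depends only on the blocks in its \emph{window} $[i-k,i+k]$. The window is \emph{long} if $k\ge2$. Expand $F$ and $G\circ\sigma^n$ in the same way. Put $c_1=c_*/15$.

\begin{lemma}\label{lem:cluster}
Let $J$ be an interval of blocks, $I\subset J$ and $n'\in\Z$. Let $\Pi$ be the sum of $\prod_{i\in I}|h_{i,k_i}|$ over all $(k_i)$ for which every window lies in $J$ and the long windows cover at least $n'$ blocks. If $\gamma,\delta$ are small and $m$ is large, then
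\[
\|\Pi\|_{L^2}\le\exp\bigl(c_1m(|J|/10-n')\bigr).
\]
\end{lemma}

\begin{proof}
Let $k_i^*$ be the largest index whose window lies in $J$. With $j$ running over block $i$, put
\[
t_i=\sum_jT^{[k_i^*m]}\circ\sigma^j,\qquad
d_{i,k}=\sum_j\bigl(T^{[km]}-T^{[(k-1)m]}\bigr)\circ\sigma^j\ge0 .
\]
Then $|h_{i,1}|\le e^{\gamma t_i}$, and $|h_{i,k}|\le2\pi\Lambda e^{\gamma t_i}d_{i,k}$ for $2\le k\le k_i^*$. Hence
\[
\sum_{k\le k_i^*}|h_{i,k}|\le e^{\gamma t_i}(1+2\pi\Lambda t_i).
\]
Also $\sum_it_i\le Cm|J|$ by \eqref{eq:budget}, and $\|d_{i,k}\|_{L^2}\le Cme^{-c_*(k-1)m}$ by \eqref{eq:trunc}.

By the Vitali covering lemma, each choice $(k_i)$ contains a disjoint family of long windows covering at least $n'/3$ blocks. For this family $\sum(k_i-1)\ge n'/15$. There are at most $4^{|J|}$ disjoint families. Fix one and sum freely over the other indices. By the arithmetic--geometric mean inequality, the result is at most
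\[
(C\Lambda me^{C\gamma m})^{|J|}\prod_{\text{family}}d_{i,k_i}.
\]
The windows in the last product are disjoint, so (M3) gives
\[
\|\Pi\|_{L^2}\le(C\Lambda m^2e^{C\gamma m})^{|J|}e^{-c_1mn'}.
\]
The claim follows from \eqref{eq:region}.
\end{proof}

Let $y_i$ be the word on blocks $i-1$ and $i$. Then $(y_i)$ is a stationary Markov chain. Let $\mathcal H$ be the finite-dimensional $L^2$ space of functions of one state, with the bilinear pairing $\langle u,v\rangle=\mu(u(y_0)v(y_0))$.

Consider one term of the full expansion. Call $i\in\{1,\dots,q\}$ a \emph{break} if the factors attached to blocks $<i$ have windows in $(-\infty,i]$ and all the others have windows in $[i-1,\infty)$. The two groups are then independent given $y_i$. If $i$ is not a break, then block $i$ lies in a long window.

For $l\ge1$ define an operator on $\mathcal H$ by
\[
(\Psi_lv)(y)=\sum\mu\Bigl(\prod_{i=0}^{l-1}h_{i,k_i}\cdot v(y_l)\Bigm|y_0=y\Bigr).
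\]
Here all blocks are complete, and the sum runs over the choices with all windows in $[-1,l]$ and no break among $1,\dots,l-1$. Put $\Psi=\sum_{l\ge1}\Psi_l$.

\begin{lemma}\label{lem:renewal}
In the region \eqref{eq:region},
\begin{equation}\label{eq:psi}
\|\Psi_1\|\le e^{C\gamma m},\qquad \sum_{l\ge2}\|\Psi_l\|\le e^{-c_1m/2}.
\end{equation}
The function $\det(I-\Psi(s))$ is holomorphic there and not identically zero, and $\widehat\cC$ extends meromorphically by
\begin{equation}\label{eq:renewal}
\mu(\bar r)\,\widehat\cC(s)=H(s)+\bigl\langle u(s),(I-\Psi(s))^{-1}v(s)\bigr\rangle .
\end{equation}
The function $H$ and the vectors $u,v\in\mathcal H$ are holomorphic and bounded by $e^{Cm}$.
\end{lemma}

\begin{proof}
The operator $\Psi_1$ involves only $h_{0,1}$, so its bound follows from \eqref{eq:budget}. For $l\ge2$ the states $y_0$ and $y_l$ use disjoint blocks. By (M3) and the Cauchy--Schwarz inequality, $\|\Psi_l\|\le C\|\Pi\|_{L^2}$, where $\Pi$ is as in Lemma~\ref{lem:cluster} with $|J|=l+2$ and $n'=l-1$. Summing over $l$ proves \eqref{eq:psi}.

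Cut every term of the expansion of \eqref{eq:laplace} at its breaks. Let $H$ be $H_0$ plus the sum of the terms without a break. Let $u$ be the sum of all initial pieces, conditioned on the state at the first break. Let $v$ be the sum of all final pieces, conditioned on the state at the last break.

To bound these sums, let $J$ be the smallest interval containing the windows of a piece. All but three of its blocks lie in long windows. Let $k,k'$ be the indices chosen for $F$ and $G$, with the value $1$ if the factor is absent. The long windows of the $h_i$ cover at least $|J|-2k-2k'-5$ blocks. Sum the absolute values over the indices $k_i$. By H\"older's inequality, \eqref{eq:trunc} and Lemma~\ref{lem:cluster}, the result has $L^1$ norm at most
\[
Ce^{-c_*(k+k'-2)m}\,e^{c_1m(2k+2k'+5-9|J|/10)}\le e^{Cm-9c_1m|J|/10}.
\]
For given $|J|$, there are at most $m|J|^4$ choices of $k$, $k'$, the length of the piece and its position in $J$. So the sums converge in $L^1$, with bound $e^{Cm}$. By (M2), the vectors $u$ and $v$ are also bounded by $e^{Cm}$ in $\mathcal H$.

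By the Markov property, the terms with $t+1$ breaks sum to $\langle u,\Psi^tv\rangle$. If $\gamma/2<\operatorname{Re}s<\gamma$, then $|h_{0,1}|\le e^{-\gamma m\inf r/2}$. For large $m$ we then have $\sum_l\|\Psi_l\|<1$, even with absolute values inside the sums, so the whole expansion converges absolutely. For these $s$ the truncated products also converge in $L^1$ to the terms of \eqref{eq:laplace}, since $|h_i^{(k)}|\le1$. This proves \eqref{eq:renewal} for these $s$, and the rest follows by continuation.
\end{proof}

\subsection{Cancellation at high frequencies}

\begin{lemma}\label{lem:cancel}
There is $c_2>0$ with the following property. If $\gamma,\delta$ are small, then almost surely, for all large $m$,
\[
\|\Psi_1^3\|\le e^{-c_2m}\qquad\text{whenever }|\operatorname{Re}s|\le\gamma,\quad e^{\delta(m-1)}\le\Lambda\le e^{\delta m}.
\]
\end{lemma}

\begin{proof}
The product $h=h_{0,1}h_{1,1}h_{2,1}$ depends on blocks $-1,\dots,3$. The states $y_0,y_3$ fix all of these except block $1$. As before, $\|\Psi_1^3\|^2\le CQ$, where
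\[
Q=Q(s,\ell)=\|\mu(h\mid y_0,y_3)\|_{L^2}^2 .
\]
Equivalently, $Q$ is the mean of $h(\omega)\overline{h(\omega')}$, where $\omega$ and $\omega'$ have law $\mu$, agree off block $1$, and are conditionally independent on it.

Put $j=\lceil\sqrt m\,\rceil$. Call the pair \emph{separated} if, for some $t$ in block $1$, the point $A^t\pi\omega$ is at distance more than $4e^{-j}$ from every $A^{t'}\pi\omega'$ with $0\le t'<3m$. We show that this is very likely.

By (M1), there is $w=O(j)$ such that cylinders of radius $w$ project to sets of diameter at most $e^{-j}$. Fix $\omega'$ and choose $\lfloor m/(2w+1)\rfloor$ disjoint intervals of radius $w$ in block $1$. Suppose that the pair is not separated, and let $t$ be the centre of one of these intervals. Then the cylinder of radius $w$ about $\sigma^t\omega$ projects into the $5e^{-j}$-neighborhood of $3m$ given points. This event has measure at most $Cme^{-2j}\le e^{-j}$. By (M3) and (M4), the pair fails to be separated with probability at most
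\[
C(Ce^{-j})^{\lfloor m/(2w+1)\rfloor}\le e^{-c_3m},
\]
where $c_3\in(0,1)$ depends only on the coding.

Now let $|\operatorname{Re}s|\le2\gamma$ and $e^{\delta m/2}\le\Lambda\le2e^{\delta m}$, and fix a separated pair. Choose a bump $\rho_\lambda$ of level $j$ whose centre is within $e^{-j}$ of $A^t\pi\omega$. The sum $\sum_{0\le t'<3m}(\rho_\lambda)_m\circ\sigma^{t'}$ vanishes at $\omega'$, and takes a value $x\in[e^{-j^{3/2}},3m]$ at $\omega$. So $h(\omega)\overline{h(\omega')}$ depends on $\xi_\lambda$ and $\xi'_\lambda$ only through the factor
\[
\exp(-sx\xi_\lambda-2\pi i\ell x\xi'_\lambda).
\]
The remaining factor is at most $e^{C\gamma m}$ in modulus, by \eqref{eq:budget}. Since $j^{3/2}=O(m^{3/4})$, one of $|s|x$ and $|\ell|x$ is at least $e^{\delta m/3}$ for large $m$. Integrate by parts $\lceil6/\delta\rceil$ times against the smooth density of the corresponding coefficient. This gives $|\Ex\,h(\omega)\overline{h(\omega')}|\le e^{C\gamma m-m}$ for large $m$. Adding the pairs that are not separated, we obtain
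\[
\Ex\,Q\le2e^{(C\gamma-c_3)m}.
\]

Integrate in $s$ and sum in $\ell$ over this range, which has total size at most $Ce^{2\delta m}$. Take $\gamma,\delta$ with $C\gamma+2\delta<c_3/4$. By Markov's inequality and the Borel--Cantelli lemma, almost surely the total integral of $Q$ is at most $e^{-c_3m/2}$ for all large $m$. Finally, $Q$ is subharmonic in $s$. The mean value inequality on discs of radius $\gamma$ gives $Q\le\gamma^{-2}e^{-c_3m/2}$ in the stated range. Take $c_2=c_3/5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
The operator $\Psi_1$ does not involve the flow. Fix $(\rho,\zeta)$ for which Lemma~\ref{lem:cancel} holds for all small rational $\gamma,\delta$. Given the flow, choose such $\gamma,\delta$ small enough for Lemmas~\ref{lem:cluster} and~\ref{lem:renewal}.

For large $\Lambda$, choose $m$ with $e^{\delta(m-1)}\le\Lambda<e^{\delta m}$. If $\gamma$ is small, \eqref{eq:psi} and Lemma~\ref{lem:cancel} give
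\[
\|\Psi^3\|\le e^{-c_2m}+7e^{C\gamma m-c_1m/2}\le\tfrac12 .
\]
Thus $\|(I-\Psi)^{-1}\|\le e^{Cm}$. By \eqref{eq:renewal}, there is $\Lambda_0$ such that $\widehat\cC$ is holomorphic for $|\operatorname{Re}s|<\gamma$ and $\Lambda\ge\Lambda_0$, with
\begin{equation}\label{eq:poly}
|\widehat\cC(s)|\le C\Lambda^C .
\end{equation}

We next exclude poles on the imaginary axis. By the mean ergodic theorem, $\varepsilon\,\widehat\cC(ib+\varepsilon)$ tends to $\int f\,P_bg\,d\nu$ as $\varepsilon\downarrow0$. Here $P_b$ is the projection onto the eigenfunctions of $\Phi^t$ with eigenvalue $e^{ibt}$. The flow induced on $M$ is ergodic, being a factor of a special flow over an ergodic map. So an eigenfunction in a single Fourier mode has constant modulus, and its powers are eigenfunctions too. If there were one with $(b,\ell)\ne(0,0)$, its powers would have frequencies $(kb,k\ell)$. Smooth approximations of them would give poles with arbitrarily large $\Lambda$, which contradicts \eqref{eq:poly}. For $(b,\ell)=(0,0)$ the limit vanishes because $\int f\,d\nu=0$. Hence $\widehat\cC$ has no pole on the axis.

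Only finitely many $\ell$ have $|\ell|\le\Lambda_0$. For these, use one large $m$. The determinants in Lemma~\ref{lem:renewal} do not depend on $f$ or $g$. Choose $0<\gamma'<\min\{\gamma,1\}$ so that they have no zeros with $0<|\operatorname{Re}s|\le\gamma'$ and $|\operatorname{Im}s|\le\Lambda_0$. The maximum principle on the rectangle $|\operatorname{Re}s|\le\gamma'$, $|\operatorname{Im}s|\le\Lambda_0$ extends \eqref{eq:poly} to the whole strip $|\operatorname{Re}s|\le\gamma'$, for all $\ell$.

Let $X$ generate $\Phi^t$, and let $\cC_j$ be the correlation of $f$ with $(1+X)^jg$. Integration by parts gives
\[
\widehat\cC(s)=\sum_{j<k}\frac{\cC_j(0)}{(s+1)^{j+1}}+\frac{\widehat\cC_k(s)}{(s+1)^k}.
\]
For large $k$, we may invert the Laplace transform and move the contour to $\operatorname{Re}s=-\gamma'$. Dropping the normalization of $f$ and $g$, we obtain
\[
|\cC(t)|\le C(1+|\ell|)^Ce^{-\gamma't}\|f\|_{C^1}\|g\|_{C^{k+1}} .
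\]
Summing over the Fourier modes gives $|\Corr_{\nu,\Phi}(f,g;t)|\le Ce^{-\gamma't}\|f\|_{C^n}\|g\|_{C^n}$ for all smooth $f,g$ and some fixed $n$. For $C^\alpha$ functions of norm one, mollification at scale $\varepsilon$ gives the bound $C(\varepsilon^\alpha+\varepsilon^{-2n}e^{-\gamma't})$. Take $\varepsilon=e^{-\gamma't/(2n+\alpha)}$.
\end{proof}

\section{Completion of the proofs}\label{sec:completion}

\subsection{Verification of the mixing assumptions}

\begin{proposition}\label{prop:final}
Suppose that $M$ is obtained from $M_0$ by inserting a plug. Then $M$ carries a smooth volume-preserving exponentially mixing flow with as many zeros as the plug. Moreover, $M\times\T$ carries such a flow without zeros.
\end{proposition}

\begin{proof}
We may assume that the flow box $N\times[0,\eta]$ has $\eta<1/2$. Let $(g_a)$ be the family used in Proposition~\ref{prop:recurrence}, and glue in the plug by $g_a\times\mathrm{id}$. The manifold is still $M$, because $g_a$ is isotopic to the identity. Call the resulting field $X_a$. A passage through $x\in N$ now takes time $\eta\,\tau(g_ax)$.

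Every orbit segment of length $1/2$ in $M_0$ contains points outside the closed box. By compactness, there is a locally constant function $t_0:\Sigma\to(0,1/2)$ such that
\[
\iota(\omega)=(\pi\omega,t_0(\omega))
\]
always lies outside the box. By a partition of unity, there is also a smooth $\chi\ge0$, supported in $\T^{d-1}\times(1/2,1)$ and away from the box, with $\int_0^1\chi(z,t)\,dt=1$ for all $z$. We regard $\iota$ as a map into $M$ and $\chi$ as a function on $M$.

Consider the seed orbit segment from $\iota(\omega)$ to $\iota(\sigma\omega)$. It enters the box at finitely many points of $S$. These entries persist for nearby $\omega$, where they are given by volume-preserving holonomy maps $\psi$. Nearby segments have no other entries in $S$, since $S$ is closed. By compactness, the duration of the corresponding segment of $X_a$ is a finite sum
\[
r(\omega)=1-t_0(\omega)+t_0(\sigma\omega)+\eta\sum_i\bigl(\tau_i^a(\omega)-1_{\Delta_i}(\omega)\bigr),
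\]
with each $\tau_i^a$ of the form \eqref{eq:taua}. We have $\inf r>0$, because $\iota(\Sigma)$ is at a positive distance from the box. By Proposition~\ref{prop:recurrence}, we can fix $a$ so that all the $\tau^a_i$ satisfy (R1)--(R3). These conditions pass to the sum, so $r$ is admissible. By (P1), the measure $d\mu\,du$ under the roof $r$ is carried to the invariant volume of $X_a$.

Choose $(\rho,\zeta)$ as in Theorem~\ref{thm:mixing}. On $M\times\T$ put
\[
\widetilde X=\frac{X_a+\zeta\chi\,\partial_\theta}{1+\rho\chi}.
\]
This smooth field preserves the product volume multiplied by $1+\rho\chi$. Along the segment from $\iota(\omega)$ to $\iota(\sigma\omega)$, the time increases by $\rho(\pi\omega)$ and the angle advances by $\zeta(\pi\omega)$. So Theorem~\ref{thm:mixing} applies, and the flow of $\widetilde X$ is exponentially mixing.

Observables independent of $\theta$ show that $X_a/(1+\rho\chi)$ is exponentially mixing on $M$. Its zeros are those of the plug. On $M\times\T$, the field $\widetilde X+\partial_\theta$ has $\theta$-component at least one, so it has no zeros. Its flow is that of $\widetilde X$ composed with rotations of $\T$. These preserve the volume and the H\"older norms of a product metric, so this flow is exponentially mixing too.
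\end{proof}

\subsection{The final vector fields}

By Moser's theorem, a diffeomorphism carries the normalized invariant volume in Proposition~\ref{prop:final} to any prescribed probability volume. This preserves exponential mixing and the number of zeros.

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Combine Proposition~\ref{prop:all} with the first assertion of Proposition~\ref{prop:final}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tori}]
If $V$ is an orientable surface, apply the first assertion of Proposition~\ref{prop:final} to the plug of Proposition~\ref{prop:three}. This covers $\T^3=\T^2\times\T$. If $\dim V\ge3$, apply Proposition~\ref{prop:all} with $M=V$, and then the second assertion of Proposition~\ref{prop:final}. This covers $\T^d=\T^{d-1}\times\T$ for every $d\ge4$.
\end{proof}

\end{document}
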